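\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\HH{\mathbb H}
\def\W{\mathcal W}
\def\area{\operatorname{area}}
\def\Im{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\title{A cutting inequality for the Willmore energy and Kusner's conjecture in genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kusner conjectured that every closed orientable surface of positive genus in $\R^n$ has Willmore energy greater than $6\pi$. We prove this in every codimension for genus two, and for hyperelliptic surfaces of any genus. The proof rests on an inequality that measures two disjoint parts of a surface in two different M\"obius gauges. The same inequality gives a short proof of the Willmore conjecture.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
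\tableofcontents

\section{Introduction}

The Willmore energy of an immersion $F:\Sigma\to S^n$ of a closed connected surface is
$$
\W(F)=\int_\Sigma(1+|H|^2)\,dA,
$$
where $H$ is half the trace of the second fundamental form. It is invariant under M\"obius transformations, and it equals $\int|H|^2dA$ for a stereographic image of the surface in $\R^n$. Round spheres have the least possible energy, $4\pi$.

Marques and Neves \cite{MN} found the price of topology in codimension one: a closed embedded surface of positive genus in $S^3$ has $\W\geq2\pi^2$. Their argument moves the surface along its normal and applies min-max theory for hypersurfaces. Neither step is available when $n\geq4$. There the expected answer is the following.

\subsection{Conjecture (Kusner \cite{K96})}\label{conj}
\textit{A closed surface in $S^n$ with $\W\leq6\pi$ is either a sphere or a M\"obius image of the Veronese projective plane.}

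\medskip

For orientable surfaces of positive genus one expects more, namely the bound $2\pi^2\approx19.74$ in every codimension.

Li and Yau \cite{LY} proved Conjecture \ref{conj} for projective planes. They also proved the bound $2\pi^2$ for a set of conformal classes of tori, which Montiel and Ros \cite{MR} enlarged. Ni and Wang \cite{NW} recently obtained that bound for all tori in $S^n$. They have announced Conjecture \ref{conj}, after partial results in \cite{NWK}, for Klein bottles. Bernstein and Ketover \cite{BK} reduced the case of odd Euler characteristic to a question about minimal surfaces of low index.

Much less is known about orientable surfaces of genus $g\geq2$ when $n\geq4$. A minimizer exists in each genus \cite{S,BaK}, so the infimum exceeds $4\pi$. For fixed $n$ it tends to $8\pi$ as $g\to\infty$ \cite{KLS}. Neither fact gives an explicit bound in a given genus. Explicit bounds are known for minimal surfaces that are full in a sphere of large dimension \cite{WX} and for Lagrangian surfaces in $\C^2$ \cite{LeeY}. To our knowledge, Conjecture \ref{conj} has not been proved for any $g\geq2$.

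A Riemann surface of genus $g\geq2$ is \emph{hyperelliptic} if it is a double cover of $\hat\C=\C\cup\{\infty\}$, necessarily with $2g+2$ branch points. Every Riemann surface of genus two is hyperelliptic. Our main result is:

\subsection*{Theorem A}
\textit{Let $\Sigma$ be a hyperelliptic Riemann surface of genus $g\geq2$, and let $F:\Sigma\to S^n$ be a conformal immersion, with $n\geq3$ arbitrary. Then
$$
\W(F)>19>6\pi .
$$
In particular, Conjecture \ref{conj} holds for all orientable surfaces of genus two. If the branch points lie on a circle, then $\W(F)\geq2\pi^2$.}

\medskip

The hypothesis concerns only the conformal structure. The immersion need not have any symmetry.

\subsection{Remark}
Theorem A falls short of the full problem in two ways. It says nothing about non-hyperelliptic classes, which are generic when $g\geq3$. And for branch points in general position it gives $19$ rather than $2\pi^2$.

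\medskip

Our second result is sharp. Let $M\subset S^3$ be a closed embedded minimal surface, other than the great sphere $\{x_1=0\}$, that is invariant under reflection in that sphere. Then $M$ meets $\{x_1=0\}$ orthogonally along disjoint closed geodesics $\gamma_1,\dots,\gamma_r$ of $M$. Given $t>0$ and $\theta\in\R^r$, cut $M$ along these curves and insert the flat cylinders $\gamma_j\times[0,t]$, gluing one end of the $j$-th cylinder with a twist $\theta_j$. Call the resulting Riemann surface $M(t,\theta)$.

\subsection*{Theorem B}
\textit{Suppose that the first nonzero eigenvalue of the Laplacian of $M$ is $2$. Then every conformal immersion $F:M(t,\theta)\to S^n$ satisfies $\W(F)\geq\area(M)$.}

\medskip

The Lawson surface $\xi_{g,1}$ \cite{L} satisfies the hypothesis \cite{CS}. It is expected to minimize $\W$ in genus $g$ \cite{K89}, and it does so in its own conformal class by \cite{LY}. Theorem B extends this, in every codimension, to a family of conformal classes that leaves every compact subset of moduli space.

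Both theorems follow from one inequality. To state it, call a decomposition $\Sigma=\Sigma_0\cup\Omega\cup\Sigma_1$ of a closed Riemann surface a \emph{condenser} if:
\begin{itemize}
\item $\Sigma_0$ and $\Sigma_1$ are disjoint nonempty compact domains with smooth boundary, and $\Omega$ is the closure of their complement;
\item there is a harmonic function $u:\Omega\to[t_0,t_1]$, smooth up to the boundary and without critical points there, with $u=t_i$ on $\partial\Sigma_i$.
\end{itemize}
Let $\nu_i=|\nabla u|\,ds$ be the flux measure on $\partial\Sigma_i$. It does not depend on the choice of conformal metric.

\subsection*{Theorem C}
\textit{Let $F:\Sigma\to S^n$ be a conformal immersion, and let $\Sigma=\Sigma_0\cup\Omega\cup\Sigma_1$ be a condenser. There are M\"obius transformations $\phi_0,\phi_1$ of $S^n$ such that
$$
\int_{\partial\Sigma_i}\phi_i\circ F\,d\nu_i=0\quad\text{in }\R^{n+1},\qquad i=0,1,
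$$
and
$$
\W(F)\geq\area(\phi_0\circ F|_{\Sigma_0})+\area(\phi_1\circ F|_{\Sigma_1}).
$$}

There is no restriction on the topology of the three pieces. For tori, Theorem C gives a new and short proof of the inequality of Marques--Neves and Ni--Wang.

\subsection*{Corollary D (\cite{MN,NW})}
\textit{Every immersed torus in $S^n$ has $\W\geq2\pi^2$.}

\section{Main ideas and organization}

\subsection{One gauge is not enough}
The method of Hersch \cite{H} and Li--Yau \cite{LY} starts from the inequality $\W(F)\geq\area(\phi\circ F)$. One chooses the M\"obius transformation $\phi$ so that the center of mass vanishes, and then applies a Poincar\'e inequality. This cannot give $2\pi^2$ in general, because every M\"obius image of a long thin torus of revolution has smaller area.

\subsection{Moving gauges}
Up to rotations, a M\"obius transformation of $S^n$ is a point of hyperbolic space $\HH^{n+1}$. We let this point vary over $\Sigma$. The Willmore energy still bounds the resulting area, up to an error term involving the derivative of the point.

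On a condenser we keep the point fixed on $\Sigma_0$ and on $\Sigma_1$. On $\Omega$ we take it to be the conformal barycenter, in the sense of Douady and Earle \cite{DE}, of the level set of $u$. Since $u$ is harmonic, the area and the error term on $\Omega$ add up to the integral of a square. We may therefore discard $\Omega$.

Averaging an immersion over a family of closed curves is also the starting point of \cite{NW}. There the gauge is fixed, and the averages are estimated through the Gauss map of the torus. That step uses the vanishing of the Euler characteristic, which Theorem C does not need. Moving centers were used for a different purpose in the monotonicity formulas of Zhu \cite{Z}.

\subsection{Two annuli}
A conformal annulus of modulus $1/2$ in $S^n$ whose boundary has center of mass zero has area at least $\pi^2$, the area of half a Clifford torus. A long torus contains two such annuli, and Corollary D follows. The bound degrades only to second order when the modulus decreases, so somewhat thinner annuli still give $6\pi$.

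\subsection{Finding the annuli}
On a hyperelliptic surface we choose two pairs of branch points that are as tight as possible, as measured by a cross-ratio. Extremality keeps the other branch points out of a definite neighborhood of each pair, and these two neighborhoods lift to the annuli we need. The same principle underlies Bavard's bound for the systole of hyperelliptic surfaces \cite{Ba}.

This is the only place where hyperellipticity is used. Some hypothesis is needed for this approach, because there are Riemann surfaces of large genus in which every nonseparating annulus is thin \cite{BS}.

\subsection{Organization}
Section \ref{gauges} proves the inequality for a moving gauge, and Section \ref{proofC} deduces Theorem C. Section \ref{annuli} treats annuli and proves Corollary D. Theorem B is proved in Section \ref{proofB}. Section \ref{quadruples} selects the branch points, and Section \ref{proofA} proves Theorem A. Appendix \ref{app} contains an estimate for an elliptic integral.

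\section{Moving gauges}\label{gauges}

\subsection{Notation}
Let $\ip{\cdot}{\cdot}$ be the form of signature $(-,+,\dots,+)$ on $\R\times\R^{n+1}$, and let
$$
\HH^{n+1}=\{P:\ip PP=-1,\ P^0>0\}.
$$
We will use twice the fact that $\ip{\cdot}{\cdot}$ is positive semidefinite on the orthogonal complement of a nonzero null vector.

Give $\Sigma$ the metric $g$ induced by $F$, and put $\hat F=(1,F)$, a null vector. For $P\in\HH^{n+1}$ define
$$
\rho=-\ip{\hat F}P>0,\qquad Y=Y_P=\hat F/\rho .
$$
Then
\begin{equation}\label{Y}
\ip YY=0,\qquad \ip YP=-1 .
\end{equation}
If $P$ is constant, a Lorentz transformation taking $P$ to $(1,0)$ takes $Y$ to $(1,\phi\circ F)$, where $\phi$ is a M\"obius transformation. The metric induced by $\phi\circ F$ is $\rho^{-2}g$.

We now allow $P$ to be a Lipschitz map $\Sigma\to\HH^{n+1}$, and keep the notation $\rho$, $Y$. Since $dY-d\hat F/\rho$ takes values in the line spanned by $\hat F$, we still have
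\begin{equation}\label{conf}
\ip{dY}{dY}=\rho^{-2}g .
\end{equation}
For vector-valued maps we write $\ip{\nabla X}{\nabla X'}=\sum_i\ip{dX(e_i)}{dX'(e_i)}$, where $e_1,e_2$ is an orthonormal frame.

\subsection{Theorem}\label{moving}
\textit{For every Lipschitz map $P:\Sigma\to\HH^{n+1}$,
$$
\W(F)\geq\int_\Sigma\Big(\rho^{-2}-\ip{\nabla P}{\nabla Y}+|\eta|^2\Big)\,dA,\qquad\text{where }\eta=\ip Y{dP}.
$$}

\begin{proof}
Let $N=\frac12\Delta\hat F=(0,H-F)$. Then
$$
\ip NN=1+|H|^2,\qquad \ip N{\hat F}=-1,\qquad \ip N{d\hat F}=0 .
$$
Let $Z=P/\rho$ and $\omega=\ip Z{d\hat F}$. Since $\ip Z{\hat F}=-1$, the vector $N-Z$ lies in $\hat F^\perp$. So do the orthonormal vectors $d\hat F(e_1)$ and $d\hat F(e_2)$. Bessel's inequality in $\hat F^\perp$ gives $\ip{N-Z}{N-Z}\geq|\omega|^2$. As $\ip ZZ=-\rho^{-2}$, this reads
$$
1+|H|^2\geq\ip{\Delta\hat F}Z+\rho^{-2}+|\omega|^2 .
$$
Integrating by parts,
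\begin{equation}\label{parts}
\W(F)\geq\int_\Sigma\Big(\rho^{-2}+|\omega|^2-\ip{\nabla\hat F}{\nabla Z}\Big)dA .
\end{equation}

From $d\log\rho=-\omega-\eta$ we get
$$
dZ=\frac{dP}\rho+(\omega+\eta)Z,\qquad dY=\frac{d\hat F}\rho+(\omega+\eta)Y .
$$
Hence
\begin{align*}
\ip{\nabla\hat F}{\nabla Z}&=\rho^{-1}\ip{\nabla\hat F}{\nabla P}+|\omega|^2+\omega\cdot\eta,\\
\ip{\nabla P}{\nabla Y}&=\rho^{-1}\ip{\nabla\hat F}{\nabla P}+|\eta|^2+\omega\cdot\eta .
\end{align*}
Subtracting these identities and substituting in \eqref{parts} proves the theorem.
\end{proof}

\section{Proof of Theorem C}\label{proofC}

For $t\in[t_0,t_1]$, let $\nu^t$ be the measure $|\nabla u|\,ds$ on the level set $\{u=t\}$, so that $\nu^{t_i}=\nu_i$. Since $u$ is harmonic, Green's formula gives
\begin{equation}\label{green}
\int f\,d\nu^t-\int f\,d\nu^s=\int_{\{s<u<t\}}\nabla f\cdot\nabla u\,dA
\end{equation}
for $s<t$ and every Lipschitz function $f$. In particular the total mass $\ell>0$ of $\nu^t$ does not depend on $t$.

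The function $u$ has finitely many critical points. Near each of them it has the form $c+\operatorname{Re}z^k$ in a holomorphic coordinate, so the lengths of its level sets are uniformly bounded. By \eqref{green} and the coarea formula, $t\mapsto\int f\,d\nu^t$ is Lipschitz, with constant at most a fixed multiple of $\sup|\nabla f|$.

\subsection{Lemma}\label{bary}
\textit{There is a Lipschitz curve $P:[t_0,t_1]\to\HH^{n+1}$ such that
\begin{equation}\label{balance}
\int Y_{P(t)}\,d\nu^t=\ell\,P(t)\qquad\text{for every }t.
\end{equation}}

\begin{proof}
Consider the function $B_t(P)=\int\log\big(-\ip{\hat F}P\big)\,d\nu^t$ on $\HH^{n+1}$. For $v\perp P$ we have
$$
dB_t(v)=-\int\ip{Y_P}v\,d\nu^t,\qquad
\operatorname{Hess}B_t(v,v)=\int\big(\ip vv-\ip{Y_P}v^2\big)\,d\nu^t .
$$
By \eqref{Y}, $P$ is a critical point exactly when $\int Y_P\,d\nu^t=\ell P$. This says that the corresponding M\"obius image of $F_*\nu^t$ has center of mass zero.

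The measure $F_*\nu^t$ has no atoms, because $F$ is finite-to-one. Hersch's lemma \cite{H,LY,DE} therefore provides a critical point. For $v\neq0$, the integrand in the Hessian is positive unless $F$ is an endpoint of the geodesic tangent to $v$. So the Hessian is positive definite, and the critical point $P(t)$ is unique.

Finally, $B_t$ and its derivatives in $P$ are Lipschitz in $t$, locally uniformly in $P$. The implicit function theorem shows that $P(t)$ is Lipschitz.
\end{proof}

Define $P:\Sigma\to\HH^{n+1}$ to be $P(t_i)$ on $\Sigma_i$ and $P(u)$ on $\Omega$. This map is Lipschitz, so Theorem \ref{moving} applies.

On $\Sigma_i$ the map $P$ is constant. Let $\phi_i$ be the corresponding M\"obius transformation. Then \eqref{balance} says that $\int\phi_i\circ F\,d\nu_i=0$, and $\Sigma_i$ contributes $\area(\phi_i\circ F|_{\Sigma_i})$ to the integral in Theorem \ref{moving}. Theorem C thus follows from the next lemma.

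\subsection{Lemma}
\textit{We have $\displaystyle\int_\Omega\big(\rho^{-2}-\ip{\nabla P}{\nabla Y}+|\eta|^2\big)\,dA\geq0$.}

\begin{proof}
Let $v=P'(t)$, so that $dP=v\,du$ almost everywhere in $\Omega$. Away from the critical points of $u$, put $Y_u=dY(\nabla u)/|\nabla u|^2$. By \eqref{conf} we have $\rho^{-2}=\ip{Y_u}{Y_u}|\nabla u|^2$. Since $|\nabla u|^2dA=d\nu^t\,dt$, the integral in the lemma equals
$$
\int_{t_0}^{t_1}\!\!\int J\,d\nu^t\,dt,\qquad J=\ip{Y_u}{Y_u}-\ip v{Y_u}+\ip vY^2 .
$$

Differentiate \eqref{balance}, using \eqref{green} with $f=Y$. For almost every $t$ this gives $\int Y_u\,d\nu^t=\ell v$, and therefore
\begin{equation}\label{zero}
\int\big(\ip vv-\ip v{Y_u}\big)\,d\nu^t=0 .
\end{equation}

Let $V=v+\ip vYP$. From \eqref{Y} and its derivative we get
$$
\ip VY=0,\qquad\ip{Y_u}Y=0,\qquad\ip{Y_u}P=-\ip vY .
$$
Since $v\perp P$, it follows that
$$
\ip VV=\ip vv-\ip vY^2,\qquad\ip{Y_u}V=\ip v{Y_u}-\ip vY^2 ,
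$$
and so
$$
\ip{Y_u-V}{Y_u-V}=J+\big(\ip vv-\ip v{Y_u}\big).
$$
The left side is nonnegative, because $Y_u-V$ is orthogonal to the null vector $Y$. By \eqref{zero}, $\int J\,d\nu^t\geq0$ for almost every $t$.
\end{proof}

\section{Balanced annuli}\label{annuli}

Let $A_h=(\R/2\pi\Z)\times[-h,h]$, with its flat conformal structure. The next lemma uses the Poincar\'e inequality in the two directions separately, as Montiel and Ros \cite{MR} do on tori.

\subsection{Lemma}\label{annulus}
\textit{Let $f:A_h\to S^n$ be a conformal immersion such that $\int_0^{2\pi}\big(f(x,h)+f(x,-h)\big)dx=0$. Then
$$
\area(f)\geq\frac{4\pi^3h}{\pi^2+4h^2}.
$$}

\begin{proof}
By conformality, $\area(f)=\int|f_x|^2=\int|f_y|^2$. Let $\bar f(y)$ be the mean of $f(\cdot,y)$. Wirtinger's inequality on each circle gives $\int|f-\bar f|^2\leq\int|f_x|^2$.

Since $\bar f(h)=-\bar f(-h)$, the rule $\bar f(y+2h)=-\bar f(y)$ extends $\bar f$ to a continuous function of period $4h$ and mean zero. Wirtinger's inequality and Jensen's inequality give
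$$
\int_{A_h}|\bar f|^2\leq\Big(\frac{2h}\pi\Big)^2\int_{A_h}|\bar f'|^2\leq\Big(\frac{2h}\pi\Big)^2\int_{A_h}|f_y|^2 .
$$
Therefore
$$
4\pi h=\int_{A_h}|f|^2=\int_{A_h}|f-\bar f|^2+\int_{A_h}|\bar f|^2\leq\Big(1+\frac{4h^2}{\pi^2}\Big)\area(f).\qedhere
$$
\end{proof}

Combining this with Theorem C, we obtain a criterion that applies in every genus.

\subsection{Proposition}\label{two}
\textit{Suppose $\Sigma$ has a condenser in which $\Sigma_0$ and $\Sigma_1$ are both conformal to $A_h$, in such a way that $\nu_0$ and $\nu_1$ correspond to $dx$ on both boundary circles. Then every conformal immersion $F:\Sigma\to S^n$ satisfies
$$
\W(F)\geq\frac{8\pi^3h}{\pi^2+4h^2}.
$$
The right side equals $2\pi^2$ when $h=\pi/2$, and exceeds $19$ when $h=1.19$.}

\subsection{Proof of Corollary D}
Write the torus as $\C/(2\pi\Z+2\pi\tau\Z)$, with coordinate $w$, where $|\tau|\geq1$, $|\operatorname{Re}\tau|\leq1/2$ and $b=\Im\tau>0$.

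If $b\leq1$, the flat metric has $\lambda_1\cdot\area=4\pi^2/b$. The inequality $\W\geq\frac12\lambda_1\cdot\area$ of Li and Yau \cite{LY} then gives the result.

If $b>1$, let $u=\operatorname{dist}(\Im w,2\pi b\Z)$, and apply Proposition \ref{two} with $\Sigma_0=\{u\leq\pi/2\}$ and $\Sigma_1=\{u\geq\pi b-\pi/2\}$. \qed

\section{Proof of Theorem B}\label{proofB}

Let $M_\pm=M\cap\{\pm x_1\geq0\}$. The two halves $M_\pm$ and the inserted cylinders form a condenser in $M(t,\theta)$, with $u$ the height function of the cylinders. Both flux measures are arc length.

For $f\in H^1(M_+)$ put $Q(f)=\int_{M_+}(|\nabla f|^2-2f^2)\,dA$. We claim that
\begin{equation}\label{Q}
Q(f)\geq0\qquad\text{whenever }\int_{\partial M_+}f\,ds=0 .
\end{equation}

By even reflection and the hypothesis on the first eigenvalue, $Q\geq0$ on functions with mean zero over $M_+$. The function $x_1$ satisfies $\Delta x_1+2x_1=0$. It vanishes on $\partial M_+$, where its outward derivative is $-1$. Hence $Q(x_1)=0$, and the associated bilinear form satisfies
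$$
Q(f,x_1)=-\int_{\partial M_+}f\,ds=0 .
$$
Since $\int_{M_+}x_1\,dA>0$, we can choose $c\in\R$ so that $f+cx_1$ has mean zero. Then $Q(f)=Q(f+cx_1)\geq0$, which proves \eqref{Q}.

Now take $\Sigma_0=M_+$ in Theorem C and apply \eqref{Q} to the components of $\phi_0\circ F$. This gives
$$
\area(\phi_0\circ F|_{M_+})=\frac12\int_{M_+}|\nabla(\phi_0\circ F)|^2dA\geq\int_{M_+}|\phi_0\circ F|^2dA=\area(M_+).
$$
The same argument applies to $M_-$. Adding the two inequalities proves Theorem B. \qed

\section{Extremal quadruples}\label{quadruples}

For four distinct points of $\hat\C$, grouped into two pairs, define
$$
\sigma(a,b;c,d)=\frac{|a-b|^2\,|c-d|^2}{|a-c|\,|a-d|\,|b-c|\,|b-d|}.
$$
This quantity is M\"obius invariant, and it does not change when the two pairs are interchanged.

Throughout this section $E\subset\hat\C$ is a finite set with at least six points. We fix two disjoint pairs of points of $E$ for which $\sigma$ is least, and call this least value $\sigma_0$.

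\subsection{Lemma}\label{small}
\textit{We have $\sigma_0<0.6181$.}

\begin{proof}
Send one point of $E$ to $\infty$ and take five of the others. Three of these five form an angle of at least $108^\circ$, possibly a straight angle. Indeed, if they are the vertices of a convex pentagon, then its angles sum to $540^\circ$. Otherwise one of them lies in the convex hull of three others, and it sees two of those at an angle of at least $120^\circ$.

Let $a$ be the vertex of this angle, and let $b,c$ be the other two points, with $|a-b|\leq|a-c|$. The law of cosines gives $|b-c|\geq2\sin54^\circ\,|a-b|$. So
$$
\sigma(a,b;c,\infty)=\frac{|a-b|^2}{|a-c|\,|b-c|}\leq\frac1{2\sin54^\circ}=\frac{\sqrt5-1}2<0.6181 .\qedhere
$$
\end{proof}

\subsection{Normalization}\label{normal}
There is a M\"obius involution that interchanges the two points within each pair. Conjugating it to $z\mapsto-z$, rescaling, and inverting if necessary, we may assume that the pairs are
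$$
\{1,-1\}\quad\text{and}\quad\{1/k,-1/k\},\qquad0<|k|\leq1 .
$$
Put $m=k^2$. Then $\sigma_0=16|m|/|1-m|^2\geq16|m|/(1+|m|)^2$, and Lemma \ref{small} gives
\begin{equation}\label{m}
|m|<0.042,\qquad\frac{|m|}{|1-m|}=\frac{\sigma_0|1-m|}{16}<0.0403 .
\end{equation}

The involution $j(z)=1/(kz)$ interchanges the two pairs. They are also extremal for the set $j(E)$, so whatever we prove about $E$ holds for $j(E)$ as well. Let
$$
E'=E\setminus\{\pm1,\pm1/k\}.
$$
For a finite point $z\in E'$ we have
$$
\sigma(\pm1,z;1/k,-1/k)=\frac{4|m|\,|z\mp1|^2}{|1-m|\,|1-mz^2|}\geq\sigma_0 .
$$
In other words, for both signs,
\begin{equation}\label{extremal}
|z\mp1|^2\,|1-m|\geq4\,|1-mz^2| .
\end{equation}

Consider the closed elliptical disk
$$
\mathcal E=\{\cos\zeta:|\Im\zeta|\leq1.228\}.
$$
For $\zeta$ in this strip, both $|\cos\zeta|^2$ and $|\sin\zeta|^2$ are at most $\cosh^21.228<3.44$.

\subsection{Lemma}\label{ellipse}
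\textit{The disks $\mathcal E$ and $j(\mathcal E)$ are disjoint, and neither contains a point of $E'$.}

\begin{proof}
If $z,z'\in\mathcal E$, then $|kzz'|<0.205\cdot3.44<1$, so $z'\neq j(z)$.

Let $z\in E'$ be finite and put $s=1-z^2$. Multiplying the two inequalities \eqref{extremal} and taking the square root,
$$
|s|\,|1-m|\geq4\,|1-m+ms|\geq4\,|1-m|-4\,|m|\,|s| .
$$
By \eqref{m}, $|s|\geq4/(1+4\cdot0.0403)>3.44$. But $|s|=|\sin\zeta|^2<3.44$ on $\mathcal E$, so $z\notin\mathcal E$. The same argument applied to $j(E)$ shows that $z\notin j(\mathcal E)$.
\end{proof}

\subsection{The height function}\label{height}
Let $T$ be the torus $y^2=(1-z^2)(1-mz^2)$, the double cover of $\hat\C$ branched at the four chosen points. The part of $T$ over $\mathcal E$ is the annulus
$$
\mathcal A=\{|\Im\zeta|\leq1.228\}/2\pi\Z,\qquad z=\cos\zeta,\quad y=-\sin\zeta\sqrt{1-m\cos^2\zeta}.
$$
On $\mathcal A$ the holomorphic form $dz/y$ equals $(1-m\cos^2\zeta)^{-1/2}d\zeta$. Define
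\begin{equation}\label{w}
w(\zeta)=\frac1{c_0}\int_0^\zeta\frac{d\xi}{\sqrt{1-m\cos^2\xi}},\qquad c_0=\frac1{2\pi}\int_0^{2\pi}\frac{d\xi}{\sqrt{1-m\cos^2\xi}} .
\end{equation}

The core of $\mathcal A$ is a simple closed curve on which $dw$ has period $2\pi$, so it represents a primitive homology class. Thus $w$ identifies $T$ with $\C/(2\pi\Z+2\pi\tau\Z)$ for some $\tau$ with $b=\Im\tau>0$, and the covering involution is $w\mapsto-w$. The function
$$
u=\operatorname{dist}(\Im w,2\pi b\Z)
$$
is even, so it descends to a function $u:\hat\C\to[0,\pi b]$.

The points $\pm1$ correspond to $w=0,\pi$, and $\pm1/k$ to the other two half-periods. So $u=0$ at $\pm1$, $u=\pi b$ at $\pm1/k$, and $u$ is harmonic on $\{0<u<\pi b\}$. Translation by the half-period over $1/k$ descends to the M\"obius involution that interchanges $1$ with $1/k$ and $-1$ with $-1/k$. This involution is $j$, and therefore
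\begin{equation}\label{sym}
u\circ j=\pi b-u .
\end{equation}
In the same way, translation by $\pi$ shows that $u(-z)=u(z)$.

\subsection{Proposition}\label{gap}
\textit{We have $\pi b>2\cdot1.19$, and $1.19<u<\pi b-1.19$ on $E'$.}

\begin{proof}
The map $w$ embeds $\mathcal A$ in the cylinder $\C/2\pi\Z$. By Lemma \ref{estimate} in the appendix, $|\Im w|>1.228-0.037>1.19$ on $\partial\mathcal A$. The band $\{|\Im w|\leq1.19\}$ in the cylinder is connected, avoids $w(\partial\mathcal A)$, and contains the interior point $w(0)=0$ of $w(\mathcal A)$. So it lies in $w(\mathcal A)$.

Projecting to $\hat\C$ gives $\{u\leq1.19\}\subset\mathcal E$. By \eqref{sym}, $\{u\geq\pi b-1.19\}\subset j(\mathcal E)$. Both assertions now follow from Lemma \ref{ellipse}.
\end{proof}

\subsection{Proposition}\label{real}
\textit{If $E$ lies on a circle, then $\pi b>\pi$, and $\pi/2<u<\pi b-\pi/2$ on $E'$.}

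\begin{proof}
The points $\pm1,\pm1/k$ lie on a circle only if $k$ is real or $|k|=1$. By \eqref{m} we may assume $0<k<1$, and then $E\subset\R\cup\{\infty\}$.

If $0\leq z\leq2.51$, then
$$
(z-1)^2(1-m)<2.3<4(1-mz^2).
$$
By \eqref{extremal} and its counterpart for $-z$, every point of $E'$ has $|z|>2.51>\cosh(\pi/2)$. Applying this to $j(E)$ as well, we find that $\cosh(\pi/2)<|z|<1/k$ on $E'$.

The lifts of the segments $[-1,1]$ and $[1,1/k]$ generate $H_1(T,\Z)$. Hence $|\Im w|$ increases from $0$ to $\pi b$ along the second segment, and there
$$
u(\cosh s)=\frac1{c_0}\int_0^s\frac{d\xi}{\sqrt{1-m\cosh^2\xi}}\geq s ,
$$
because the integrand is at least $(1-m)^{-1/2}\geq c_0$. So $u>\pi/2$ on $E'$, and by \eqref{sym} also $u<\pi b-\pi/2$ on $E'$. Since $E'$ is nonempty, $\pi b>\pi$.
\end{proof}

\section{Proof of Theorem A}\label{proofA}

Let $p:\Sigma\to\hat\C$ be the hyperelliptic covering and $E$ its set of branch points. Since $g\geq2$, the set $E$ has at least six points. Choose an extremal quadruple, normalize it as in \ref{normal}, and let $u$ be the function of \ref{height}. Put $h=\pi/2$ if $E$ lies on a circle, and $h=1.19$ otherwise.

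By Propositions \ref{gap} and \ref{real}, the sets
$$
D_0=\{u\leq h\},\qquad D_1=\{u\geq\pi b-h\}
$$
are disjoint and contain no point of $E'$. Each is a closed disk, being the quotient of a flat band in $T$ by the covering involution. The only points of $E$ in $D_0$ are $\pm1$, and the only ones in $D_1$ are $\pm1/k$.

A double cover of a disk is determined by its branch points. So $\Sigma$ and $T$ are isomorphic over $D_0$, and also over $D_1$. It follows that $\Sigma_i=p^{-1}(D_i)$ is conformal to $A_h$. In the coordinates $(x,y)$ of $A_h$, we have $u\circ p=|y|$ on $\Sigma_0$ and $u\circ p=\pi b-|y|$ on $\Sigma_1$.

The function $u\circ p$ is harmonic wherever $0<u\circ p<\pi b$, including at the points over $E'$, because $p$ is holomorphic. It has no critical points on $\partial\Sigma_0\cup\partial\Sigma_1$, and its flux measure on each of the four boundary circles is $dx$. Thus $\Sigma_0$, $\Sigma_1$ and $\Omega=\{h\leq u\circ p\leq\pi b-h\}$ form a condenser as in Proposition \ref{two}.

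We conclude that $\W(F)\geq2\pi^2$ if the branch points lie on a circle, and that in the remaining case
$$
\W(F)\geq\frac{8\pi^3\cdot1.19}{\pi^2+4\cdot1.19^2}>19 .
$$
Since $2\pi^2>19>6\pi$, this proves Theorem A. \qed

\appendix
\section{}\label{app}

We show that the flat coordinate \eqref{w} stays close to the elliptic coordinate $\zeta$.

\subsection{Lemma}\label{estimate}
\textit{If $|m|\leq0.042$ and $|\Im\zeta|\leq1.228$, then $|w(\zeta)-\zeta|<0.037$.}

\begin{proof}
Put $\mu=0.042$ and $s=1.228$, so that $\mu\cosh^2s<0.1445$. The binomial series for $(1-x)^{-1/2}$ has positive coefficients, and each even power of $\cos\zeta$ is a nonnegative combination of the functions $\cos2l\zeta$. Hence, for $|\Im\zeta|\leq s$,
$$
(1-m\cos^2\zeta)^{-1/2}=\sum_{l\geq0}c_l(m)\cos2l\zeta ,
$$
where each $c_l$ is a power series in $m$ with nonnegative coefficients. In particular $|c_l(m)|\leq c_l(\mu)$.

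The constant $c_0$ in \eqref{w} is $c_0(m)=1+m/4+\cdots$. We have
$$
1.0105\leq c_0(\mu)\leq(1-\mu)^{-1/2}<1.022,\qquad|c_0(m)|\geq2-c_0(\mu)>0.978 .
$$
Integrating term by term and using $|\sin2l\zeta|\leq\cosh2ls$,
\begin{align*}
|w(\zeta)-\zeta|&=\Big|\frac1{c_0(m)}\sum_{l\geq1}c_l(m)\frac{\sin2l\zeta}{2l}\Big|
\leq\frac1{1.956}\sum_{l\geq1}c_l(\mu)\cosh2ls\\
&=\frac{(1-\mu\cosh^2s)^{-1/2}-c_0(\mu)}{1.956}
\leq\frac{1.0812-1.0105}{1.956}<0.037 .\qedhere
\end{align*}
\end{proof}

\begin{thebibliography}{99}

\bibitem{BaK} M. Bauer and E. Kuwert, \emph{Existence of minimizing Willmore surfaces of prescribed genus}, Int. Math. Res. Not. (2003), 553--576.

\bibitem{Ba} C. Bavard, \emph{La systole des surfaces hyperelliptiques}, pr\'epublication, ENS Lyon, 1992.

\bibitem{BK} J. Bernstein and D. Ketover, \emph{Willmore energy and minimal fillings}, arXiv:2610.26331.

\bibitem{BS} P. Buser and P. Sarnak, \emph{On the period matrix of a Riemann surface of large genus}, Invent. Math. 117 (1994), 27--56.

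\bibitem{CS} J. Choe and M. Soret, \emph{First eigenvalue of symmetric minimal surfaces in $S^3$}, Indiana Univ. Math. J. 58 (2009), 269--281.

\bibitem{DE} A. Douady and C. J. Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. 157 (1986), 23--48.

\bibitem{H} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris 270 (1970), A1645--A1648.

\bibitem{K89} R. Kusner, \emph{Comparison surfaces for the Willmore problem}, Pacific J. Math. 138 (1989), 317--345.

\bibitem{K96} R. Kusner, \emph{Estimates for the biharmonic energy on unbounded planar domains, and the existence of surfaces of every genus that minimize the squared-mean-curvature integral}, in Elliptic and Parabolic Methods in Geometry, A K Peters, 1996, 67--72.

\bibitem{KLS} E. Kuwert, Y. Li and R. Sch\"atzle, \emph{The large genus limit of the infimum of the Willmore energy}, Amer. J. Math. 132 (2010), 37--51.

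\bibitem{L} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. 92 (1970), 335--374.

\bibitem{LeeY} J. Lee and E. Yeon, \emph{The Lagrangian Willmore conjecture in $\C^2$}, arXiv:2611.39701.

\bibitem{LY} P. Li and S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. 69 (1982), 269--291.

\bibitem{MN} F. C. Marques and A. Neves, \emph{Min-max theory and the Willmore conjecture}, Ann. of Math. 179 (2014), 683--782.

\bibitem{MR} S. Montiel and A. Ros, \emph{Minimal immersions of surfaces by the first eigenfunctions and conformal area}, Invent. Math. 83 (1986), 153--166.

\bibitem{NWK} R. Ni and P. Wang, \emph{Willmore energy estimates for Klein bottles}, arXiv:2609.36519.

\bibitem{NW} R. Ni and P. Wang, \emph{The Willmore conjecture for $2$-tori in the $n$-sphere}, arXiv:2612.14351.

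\bibitem{S} L. Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. 1 (1993), 281--326.

\bibitem{WX} P. Wang and Z. Xie, \emph{Area gaps for minimal surfaces in spheres}, arXiv:2610.28317.

\bibitem{Z} J. J. Zhu, \emph{Moving-centre monotonicity formulae for minimal submanifolds and related equations}, J. Funct. Anal. 274 (2018), 1530--1552.

\end{thebibliography}

\end{document}
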